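# Efficient inference for rough volatility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exact asymptotic information that high-frequency prices carry about the roughness $H$, the volatility of volatility and the leverage of a latent fractional volatility. We prove local asymptotic mixed normality (LAMN) for the continuous-time model, for every $H\in(0,1)$, with leverage, and with or without microstructure noise. We compute the smallest possible asymptotic variance for $H$ in closed form and construct an estimator that attains it. The optimal rate is $n^{-1/(4H+2)}$ without noise and $n^{-1/(8H+4)}$ with noise.

## 1. Results

Let $B,B'$ be independent Brownian motions on $[0,1]$. For $\theta=(H,\nu,\rho)\in(0,1)\times\mathbb R\times(-1,1)$, put $\eta=e^\nu$, $\bar\rho=\sqrt{1-\rho^2}$ and $k_\theta(t)=\eta\, t_+^{H-1/2}/\Gamma(H+\frac12)$. The log-price is
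$$S_t=\int_0^t\sigma(X_s)\,dB_s,\qquad X_t=x_0+\int_0^tk_\theta(t-s)(\rho\,dB_s+\bar\rho\,dB'_s).\tag{1}$$
The function $\sigma>0$ is known and smooth. We assume that $(\log\sigma)'$ and all its derivatives are bounded, and that $\inf(\log\sigma)'>0$. Up to drifts, which Proposition 4 allows, $\sigma=\exp$ gives the standard log-normal rough volatility model [1, 6], in Riemann–Liouville form.

We observe
$$Y_j=S_{j/n}+\tau\xi_j,\qquad j=1,\dots,n,$$
where $\tau\ge0$ is known and the $\xi_j$ are i.i.d. $N(0,1)$, independent of $(B,B')$. Let $\mathbf P^n_\theta$ be the law of $Y$.

### Previous results

Rates for latent volatility parameters go back to Hoffmann [10] for $H=\frac12$ and Rosenbaum [15] for $H>\frac12$. For rough volatility, the best results I know are the following.

* Chong, Hoffmann, Liu, Rosenbaum and Szymanski [5] prove that $n^{-1/(4H+2)}$ is the minimax rate for $H$ in the log-normal model. They assume no leverage and no noise, and their bounds hold up to constants.
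* The same authors [4] obtain a central limit theorem at this rate in a semiparametric class with leverage. They give no efficiency bound.
* Chen, Cheng, Wang and Xiong [3] estimate integrated leverage for known $H$, at rate $n^{-1/(4H+2)}$ without noise and $n^{-1/(8H+4)}$ with noise.
* Local asymptotic normality is known for Gaussian substitutes of the problem: fractional Brownian motion observed directly [2] or in additive Gaussian noise [16].

To my knowledge, no likelihood expansion or sharp bound was known for (1) itself, even for $H=\frac12$. Nor do I know of a lower bound for $H$ with leverage, or of a proof of the optimal rate with noise.

### New results

Set
$$m=\begin{cases}n,&\tau=0,\\ \sqrt n,&\tau>0,\end{cases}\qquad \iota(x)=\Big(\frac{\sigma'(x)}{\sigma(x)}\Big)^2\times\begin{cases}2,&\tau=0,\\ \sigma(x)/(2\tau),&\tau>0.\end{cases}$$
Let $N=m^{1/(2H+1)}$. As in [2], the rate matrix is not diagonal:
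$$R_nh=N^{-1/2}(h_1,\ h_2+h_1\log N,\ h_3).$$
Put $(a_1,a_2)=\sqrt{\iota(x)}\,\eta\,(i\lambda)^{-H-1/2}(\rho,\bar\rho)$. With $\partial_h$ the derivative in $\theta$ in direction $h$, define symmetric matrices by
$$h^\top I_\theta(x)h=\frac1{2\pi}\int_{\mathbb R}\Big\{\frac{|\partial_ha_1|^2}{1+|a_2|^2}+\frac12\big(\partial_h\log(1+|a_2|^2)\big)^2\Big\}d\lambda,\qquad J=\int_0^1I_\theta(X_u)\,du.\tag{2}$$
Below, $\zeta\sim N(0,\mathrm{Id}_3)$ is independent of everything else.

**Theorem 1 (LAMN).** *For all $\theta$ and $x_0$, the matrix $J$ is positive definite. There are statistics $\Lambda_n,J_n$ such that under $\mathbf P^n_\theta$, for every $h\in\mathbb R^3$,*
$$\log\frac{d\mathbf P^n_{\theta+R_nh}}{d\mathbf P^n_\theta}=h^\top\Lambda_n-\tfrac12h^\top J_nh+o_P(1).$$
*Moreover, $J_n\to J$ in probability and $\Lambda_n\to J^{1/2}\zeta$ stably in law.*

For $\sigma=\exp$ and $\tau=0$, the matrix $J$ is deterministic and the model is locally asymptotically normal.

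**Theorem 2 (efficient estimation).** *There is an estimator $\hat\theta_n$, not using $x_0$, such that for all $\theta$ and $x_0$,*
$$R_n^{-1}(\hat\theta_n-\theta)=J^{-1}\Lambda_n+o_P(1)\longrightarrow J^{-1/2}\zeta\quad\text{stably in law}.$$
*This also holds along convergent sequences of true values.*

**Corollary 3 (sharp bound for $H$).** *Let $p=2H+1$, $A=\pi/(p\sin(\pi/p))$ and $\lambda_u=(\iota(X_u)\bar\rho^2\eta^2)^{1/p}$. Let $\mathcal V$ be the variance of $\log\lambda_u$ under the probability on $[0,1]$ proportional to $\lambda_u\,du$. Then $J_H:=1/(J^{-1})_{11}$ equals*
$$J_H=\frac A\pi\int_0^1\lambda_u\,du\,\Big\{\frac{\rho^2}{1-\rho^2}\Big(A^2+\frac{\pi^2}4+\mathcal V\Big)+\frac{4H}{2H+1}\Big(A^2-\frac1{4H^2}+\mathcal V\Big)\Big\}.\tag{3}$$
*For all estimators $\hat H_n$ and every bounded, continuous, nondecreasing loss $\mathcal L$,*
$$\lim_{c\to\infty}\liminf_{n\to\infty}\sup_{|h|\le c}\mathbf E^n_{\theta+R_nh}\,\mathcal L\big(|\sqrt N(\hat H_n-H)-h_1|\big)\ge\mathbb E\,\mathcal L\big(J_H^{-1/2}|\zeta_1|\big).$$
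*The first coordinate of $\hat\theta_n$ attains equality.*

Leverage therefore leaves the rate unchanged but can change the constant greatly. Take $\sigma=\exp$, $\tau=0$ and $H=0.1$. By (3), the optimal asymptotic variance at $\rho=-0.7$ is about 21 times smaller than at $\rho=0$. For fixed $\rho\ne0$, this ratio grows like $H^{-3}$ as $H\to0$.

**Proposition 4 (drifts).** *Fix $x_0$. Theorems 1 and 2 remain true if, under $\theta$, the pair $(B,B')$ has a density $Z_\theta$ with respect to Wiener measure and $\theta\mapsto Z_\theta$ is continuous in $L^1$. The estimator is unchanged.*

By Girsanov's theorem this covers, for example, a bounded price drift, the Itô correction, and the deterministic compensator in the rough Bergomi model.

**Scope.** The volatility factor is Gaussian up to a change of measure, so the rough Heston model and the semiparametric class of [4] are not covered. The estimator shows that the bound is sharp. It has a non-explicit tuning sequence, and I make no finite-sample claims.

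**Method.** Following Gobet [9] and Gloter and Gobet [7], we write the score as the conditional expectation of a divergence on Wiener space. We choose the vector field so that its divergence is already almost a function of the data. For small $H$, natural statistics have many bias terms larger than their fluctuations; these are removed iteratively in [4, 5]. Here one recursion (Lemma 9) removes them all without computing them explicitly.

## 2. Rescaling

In Sections 2–5, fix $\theta_*$, $x_*$ and a deterministic sequence $H_n\to H_*$. Put
$$N=m^{1/(2H_n+1)},\qquad \varepsilon=N^{-H_n}=(N/m)^{1/2}.$$
Multiply time by $N$, and multiply prices and Brownian motions by $\sqrt N$, keeping the same letters. On $[0,N]$,
$$X_t=x_0+\varepsilon G_t,\qquad G_t=\int_0^t\kappa_1(t-s)\,dB_s+\int_0^t\kappa_2(t-s)\,dB'_s,$$
where $(\kappa_1,\kappa_2)=(\rho k_\vartheta,\bar\rho k_\vartheta)$ and
$$\vartheta=(H,\ \nu+(H_n-H)\log N,\ \rho).$$
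We use $\vartheta$ as the parameter. Let $\Theta_n$ consist of those $\vartheta$ in a small fixed ball around $\theta_*$ with $|H-H_n|\le1/\log n$. There $\varepsilon N^H\asymp1$. All bounds are uniform on $\Theta_n$ for large $n$. In particular, $\sup_t|X_t|$ has bounded exponential moments and $\|X_s-X_t\|_2\lesssim\varepsilon|s-t|^H$.

Limits are taken along any *admissible* sequence of true values, meaning that $x_0\to x_*$, $\vartheta\to\theta_*$ and $(H-H_n)\log n\to0$. Then $X_{Nu}\to X^*_u$ in $L^2$, uniformly in $u$, where $X^*$ is the process (1) with parameters $\theta_*,x_*$.

Realize the $\xi_j$ as normalized increments of a third Brownian motion $B''$. Let $D$, $\delta$ and $\|\cdot\|_{1,p}$ be the Malliavin derivative, divergence and Sobolev norms for $(B,B',B'')$. The underlying space $\mathcal H=L^2([0,N];\mathbb R^3)$ is identified by scaling with a fixed Hilbert space. Write $D_uF=\langle DF,u\rangle$. We use the standard facts [13]
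$$\mathbb E\,D_uF=\mathbb E\,F\delta(u),\qquad\delta(Fu)=F\delta(u)-D_uF,\qquad\|\delta(u)\|_p\le C_p\|u\|_{1,p}.$$
The last is Meyer's inequality, which also holds for Hilbert-valued fields.

### Cells

We diagonalize the noise on short cells, in the spirit of [8, 14]. Group the sampling intervals into cells of $K=\lceil n\sqrt\varepsilon/N\rceil$ intervals. Cell $i$ has left endpoint $t_i$ and length $\Delta\sim\sqrt\varepsilon$. The last cell absorbs the remainder, and $K,\Delta$ are adjusted there.

For $\alpha=(i,l)$ with $0\le l<K$, let $e_\alpha$ be supported on cell $i$. It equals $\Delta^{-1/2}$ if $l=0$. Otherwise it equals $(2/\Delta)^{1/2}\cos(\pi l(j-\frac12)/K)$ on the $j$th interval. These functions are orthonormal.

Let $y_\alpha$ be the $e_\alpha$-weighted sum of the observed returns, after deleting the noise at the cell's endpoints. Summation by parts gives
$$y_\alpha=\int\sigma(X_s)e_\alpha(s)\,dB_s+\tau_lz_\alpha,\qquad\tau_l=2\tau\sqrt n\,\sin\frac{\pi l}{2K}.\tag{4}$$
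For $l\ge1$, $z_\alpha$ is the $l$th orthonormal sine coefficient of the noise inside the cell. Let $z_{i,0}$ be the noise variable at its right endpoint. Then $z_\alpha=\int e'_\alpha\,dB''$, with orthonormal $e'_\alpha$ supported on cell $i$. The data $Y$ are a fixed linear function of $(y_\alpha)$ and $(z_{i,0})$.

Put $\beta_\alpha=\int e_\alpha\,dB$. For a level $x$, with $\sigma=\sigma(x)$, put
$$c_l=\frac{\sigma}{\sqrt{\sigma^2+\tau_l^2}},\qquad\bar c_l=\sqrt{1-c_l^2},\qquad V_\alpha=c_l\beta_\alpha+\bar c_lz_\alpha,\qquad p_l=\frac{\sigma'}\sigma c_l^2.$$
Then
$$\sum_l\frac1{1+\tau_l^2}\lesssim\frac\Delta{\varepsilon^2},\qquad\frac{2\varepsilon^2}\Delta\sum_{l\ge1}p_l^2\to\iota(x).\tag{5}$$
For $\tau=0$ this follows from $K=\Delta/\varepsilon^2$. For $\tau>0$, use $K/\sqrt n=\Delta/\varepsilon^2\to\infty$ and Riemann sums, with $\int_0^\infty(1+\pi^2\tau^2u^2/\sigma^2)^{-2}du=\sigma/(4\tau)$.

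## 3. Local functionals

Let $\gamma=(1-H_*)/2$, and let $\mathcal H_t$ be $\mathcal H$ with the norm
$$\|h\|_t^2=\int|h(r)|^2(1+|r-t|)^{1+\gamma}dr.$$

**Definition.** A family of random variables $\Phi_t(x,\vartheta)$, indexed also by $n$, is *local* if
$$\|\partial D^k\Phi_t(x,\vartheta)\|_{L^p(\mathcal H_t^{\otimes k})}\le Ce^{C|x|}$$
for all $k\ge0$, $p<\infty$ and all partial derivatives $\partial$ of any order in $(x,\vartheta)$. The constant may depend on $k,p,\partial$, but not on $n,t,x,\vartheta$. A *local field* is an $\mathcal H_t$-valued family with the same bounds. We write $\Phi=\mathcal O(r_n)$ if $\Phi/r_n$ is local, and call $\Phi$ *small* if this holds for some $r_n\to0$.

The variable $x$ stands for the level $X_t$. Locality has the following properties.

1. It is preserved by sums, products, $\mathbb E$ and $D$. It is preserved by $\delta$, by Meyer's inequality and the relation $D\delta(v)=v+\delta(Dv)$.
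2. If $\Phi$ is local, then $\Phi-\mathbb E\Phi=\delta(v^\Phi)$ for the local field $v^\Phi=\int_0^\infty e^{-s}\mathcal P_sD\Phi\,ds$. Here $\mathcal P_s$ is the Ornstein–Uhlenbeck semigroup, a contraction on Hilbert-valued $L^p$.
3. Suppose $\Phi_{t,s}$ is adapted in $s$ and is local uniformly in $s\in[t,t+L]$. Then $\int_t^{t+L}f(s)\Phi_{t,s}\,dB_s=\mathcal O(\|f\|_2)$ for deterministic $f$. This follows by differentiating and applying the Burkholder–Davis–Gundy (BDG) inequality. All of $B''$ may be included in the initial $\sigma$-field.
4. By Sobolev's inequality on unit intervals, $\sup_xe^{-C|x|}|\Phi_t(x)|$ is bounded in $L^p$ for large $C$, and likewise for derivatives. Hence we may substitute for a level any variable with exponential moments of all orders, and apply the chain rule.

**Lemma 5.** *Fix $L$, and let $t\le s\le t+L$.*

*(i) $\varepsilon^{-1/2}(X_s-X_t)$ is small.*

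*(ii) If $v$ is a local field, then $\langle v_t,DX_t\rangle=\mathcal O(\sqrt\varepsilon)$.*

*(iii) Let $\mu$ be a signed measure on $[t,t+L]$ with bounded total variation, whose mass and first moment about $t$ are $O(N^{-2})$. Then $\int(G_s-G_t)\,\mu(ds)$ is local.*

*Proof.* At distance $r\ge1$, the kernel of $G_s-G_t$ is $O(r^{H-3/2})$ and that of $G_t$ is $O(r^{H-1/2})$. Derivatives in $\vartheta$ only add logarithms. Thus, up to powers of $\log N$,
$$\|D(X_s-X_t)\|_t^2\lesssim\varepsilon^2+N^{\gamma-1},\qquad\int\frac{|D_rX_t|^2\,dr}{(1+|r-t|)^{1+\gamma}}\lesssim\varepsilon^2+N^{-1}.$$
Both are smaller than $\varepsilon$ by a power of $N$, since $H_*+\gamma<1$. In (iii), the kernel is $O(r^{H-5/2}+N^{-2}r^{H-3/2})$. ∎

### Averages

Cauchy–Schwarz at each point $r$ gives
$$\Big\|\int h_t\,dt\Big\|^2\lesssim\int\|h_t\|_t^2\,dt.\tag{6}$$
The same holds for tensors, with the weight on just one factor. For a local field $v$, define
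$$\mathbb I(v)=N^{-1/2}\,\delta\Big(\int_0^Nv_t(X_t)\,dt\Big).$$
Since $\|DX_t\|\lesssim1$, Meyer's inequality and (6) give, for deterministic real $w_t$,
$$\|\mathbb I(wv)\|_2^2\lesssim N^{-1}\int_0^Nw_t^2\,dt.\tag{7}$$
We also use the substitution formula [13, §3.2]
$$(\delta v_t)(X_t)=\delta\big(v_t(X_t)\big)+\langle\partial_xv_t(X_t),DX_t\rangle.\tag{8}$$

A limit *in the bulk* is a limit for fixed $x$, with $t\to\infty$ and $N-t\to\infty$. If $\Phi$ is local and $\mathbb E\Phi_t(x)\to b(x)$ in the bulk, then
$$N^{-1}\int_0^N\Phi_t(X_t)\,dt\to\int_0^1b(X^*_u)\,du\quad\text{in }L^2.\tag{9}$$
Indeed, apply (8) to $v^\Phi$. By (7) and Lemma 5(ii), we may replace $\Phi_t$ by $\mathbb E\Phi_t$. These functions are locally equicontinuous and exponentially bounded, so dominated convergence applies.

### Symbols

For $\varphi\in C_c^\infty$, put
$$\Xi_t(\varphi)=\varepsilon\sum_{i,\,l\ge1}\varphi(t_i-t)\,p_l\,(V_\alpha^2-1).$$
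A *test function* is $f=(f_1,f_2,f_3)^\top$ with $\int_{\mathbb R}|f|^2(1+|r|)^{1+\gamma}dr<\infty$ and $f_3\in C_c^\infty$. It may depend on $x$, continuously in this norm. Set
$$M_t(f)=\int_0^Nf_1(s-t)\,dB_s+\int_0^Nf_2(s-t)\,dB'_s+\iota(x)^{-1/2}\,\Xi_t(f_3).$$
In the bulk, $M_t$ converges to three-dimensional Gaussian white noise, in finite-dimensional distributions and with all moments. To see this, note that the three terms are uncorrelated and that (5) gives the covariances. The cells contribute independent terms of chaos order at most two, whose maximal variance tends to zero. So Lyapunov's theorem applies.

Write $\hat f(\lambda)=\int e^{-i\lambda r}f(r)\,dr$ and $\operatorname{sym}\mathsf A=(\mathsf A+\mathsf A^*)/2$. A local $\Phi$ has *symbol*
$$\mathsf S(x,\lambda)=\sum_j\operatorname{sym}(\hat f_j\hat g_j^*)$$
if the sum is finite and the variance of $\Phi_t-\sum_jM_t(f_j)M_t(g_j)$ tends to zero in the bulk. The symbol of a field $v$ means the symbol of $\delta v$. Put
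$$(\mathsf S,\mathsf T)_x=\frac1\pi\int\operatorname{tr}(\mathsf S\mathsf T)\,d\lambda.$$
By Wick's formula, $\operatorname{Cov}(\Phi_t,\Phi_{t+r})$ converges in the bulk to some $C(x,r)$. Test functions lie in $L^1\cap L^2$, so $\int|C(x,r)|\,dr$ is locally bounded in $x$. Parseval's identity gives $\int C(x,r)\,dr=(\mathsf S,\mathsf S)_x$.

**Proposition 6.** *If a local field $v$ has symbol $\mathsf S$, then $\mathbb I(v)$ converges stably to a centered mixed normal law with variance $\int_0^1(\mathsf S,\mathsf S)_{X^*_u}\,du$.*

*Proof.* Write $F=\mathbb I(v)=\delta(U)$ with $U=N^{-1/2}\int v_t(X_t)\,dt$. Both $F$ and $U$ are bounded in $L^2$. We use the theorem of Nourdin and Nualart [12, Theorem 3.1 with $q=1$]. It says that $F$ converges stably to $N(0,\Sigma)$ provided that, in $L^1$, $\langle U,h\rangle\to0$ for every fixed $h$ and $\langle U,DF\rangle\to\Sigma$.

For the first condition, it suffices by density to take $h=N^{-1/2}h_0(\cdot/N)$ with $h_0$ bounded. Now $\mathbb Ev_t$ is the kernel of the first chaos component of $\delta v_t$. It tends to zero in $\mathcal H$ in the bulk. Indeed, the only odd terms of $M_t(f)M_t(g)$ are products of a Gaussian variable with some $\Xi_t$, whose kernel has operator norm $O(\varepsilon)$. Since $\mathbb Ev_t$ is also bounded in $\mathcal H_t$, the local functional $\langle v_t,h_0(\cdot/N)\rangle$ has mean tending to zero. By (9), $\langle U,h\rangle\to0$ in $L^2$.

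For the second condition, let $\Phi=\delta v-\langle\partial_xv,DX_t\rangle$. By (8), $DF=U'+U''$, where
$$U'=N^{-1/2}\int(D\Phi_t)(X_t)\,dt,\qquad U''=N^{-1/2}\int\delta\big(\partial_xv_t(X_t)\big)\,DX_t\,dt.$$
The deterministic maps $u\mapsto DX_{Nu}$ converge uniformly to a continuous map. Approximate it by a step function, and apply (7) to each coordinate in an orthonormal basis. This shows that, up to an arbitrarily small $L^2$ error, $U''$ is a combination of finitely many fixed vectors with $L^2$-bounded coefficients. Hence $\langle U,U''\rangle\to0$ in $L^1$.

Finally,
$$\langle U,U'\rangle=N^{-1}\iint\langle v_s(X_s),(D\Phi_t)(X_t)\rangle\,ds\,dt.$$
If $|s-t|>R$, every point is at distance at least $R/2$ from $s$ or from $t$. The proof of (6) therefore bounds this region by $O(R^{-\gamma/2})$ in $L^1$. On $|s-t|\le R$ we may replace $X_s$ by $X_t$ and $\Phi$ by $\delta v$. Duality gives $\mathbb E\langle v_s,D\delta v_t\rangle=\operatorname{Cov}(\delta v_s,\delta v_t)$. By (9), this region contributes $\int_0^1\int_{-R}^RC(X_u^*,r)\,dr\,du$ in the limit. Let $R\to\infty$. ∎

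## 4. Statistics

Let $\mathcal D=C_c^\infty(1,\infty)$, and let $\mathcal D_0$ consist of the $\varphi\in\mathcal D$ with $\int\varphi=\int r\varphi(r)\,dr=0$. Every functional or field built from such functions is set to zero for $t>N-L$. Here $L\ge3$ is a constant such that the supports lie in $(1,L-1)$.

A statistic of returns after time $t$ is regarded as a function of $x$, by writing $X_s=x+(X_s-X_t)$. Its observed value is its value at $x=X_t$.

If $\tau=0$, let $\hat y_\alpha=y_\alpha$. If $\tau>0$, define $\hat y_\alpha$ like $y_\alpha$, but replace each noise-free endpoint price by the average of the preceding $\lceil\sqrt n\rceil$ observations.

**Lemma 7.** *Let $\varphi$ be bounded and supported in $[1,L-1]$, and let $|q_l|\lesssim(1+\tau_l^2)^{-2}$. Write $\varphi_i=\varphi(t_i-t)$. With sums over $i$ and $l\ge1$,*
$$\varepsilon\sum\varphi_iq_l(\hat y_\alpha^2-\tau_l^2)=\varepsilon\sum\varphi_iq_l(\sigma(x)^2+\tau_l^2)(V_\alpha^2-1)+\frac1\varepsilon\int\sigma(x+X_s-X_t)^2\mu(ds)+\text{small}.$$
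*The first term on the right is local, and $\mu(ds)=\varepsilon^2\sum\varphi_iq_le_\alpha(s)^2\,ds$ has bounded total variation.*

*Proof.* If $\tau>0$, the errors $E_\pm$ in the two endpoint prices of a cell are $\mathcal O(\varepsilon)$. Indeed, the averaging window has length $\asymp\varepsilon^2$, and the averaged noise has size $\sqrt Nn^{-1/4}=\varepsilon$. We have $\hat y_\alpha-y_\alpha=e_\alpha^+E_+-e_\alpha^-E_-$, where $e_\alpha^\pm=O(\Delta^{-1/2})$ are the end values of $e_\alpha$. By orthonormality and (5),
$$\sum_lq_le_\alpha^\pm y_\alpha=\mathcal O(1/\varepsilon),\qquad\sum_lq_l(\hat y_\alpha-y_\alpha)^2=\mathcal O(1).$$
Since $O(1/\Delta)$ cells are involved, replacing $\hat y$ by $y$ costs $\mathcal O(\varepsilon/\Delta)$, which is small.

Now expand $y_\alpha^2$ using (4) and Itô's formula. The bracket term is the integral against $\mu$. The remaining terms are a double Itô integral, a cross term with $z$, and $\varepsilon\sum\varphi_iq_l\tau_l^2(z_\alpha^2-1)$. Their deterministic kernels have squared $L^2$ norms at most a constant times
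$$\varepsilon^2\sum\varphi_i^2q_l^2(1+\tau_l^2)^2\lesssim1.$$
By property 3 and Lemma 5(i), these terms are local, and replacing $\sigma(x+X_s-X_t)$ by $\sigma(x)$ in them has a small effect. This gives the first term on the right. The bound on $\mu$ follows from (5). ∎

Let $\hat s_t$ be the weighted average of $\hat y_\alpha^2-\tau_l^2$ over $t_i\in[t+1,t+2]$ and $l\ge1$, with weights proportional to $(1+\tau_l^2)^{-2}$. Let $\hat X_t$ solve
$$\sigma(\hat X_t)^4=\hat s_t^2+N^{-1}.$$
For $\varphi\in\mathcal D_0$, define the statistics
$$O^1_t(\varphi)=\frac{\sqrt\Delta}{\sigma(\hat X_t)}\sum_i\varphi_i\hat y_{i,0},\qquad O^2_t(\varphi)=\frac{\varepsilon}{\sqrt{\iota(\hat X_t)}}\sum_{i,\,l\ge1}\frac{\varphi_i\,p_l(\hat X_t)}{\sigma(\hat X_t)^2+\tau_l^2}(\hat y_\alpha^2-\tau_l^2).$$
Let $\mathbf e=(1,0,0)$ and $\mathbf a=(a_1,a_2,1)$ be row vectors, evaluated at $\theta_*$. Note that $a_j=\sqrt\iota\,\hat\kappa_j$.

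**Lemma 8.** *We have $\hat X_t=x+\mathcal O(\sqrt\varepsilon)$ and $\mathbb Ee^{p|\hat X_t|}\le C_pe^{C_p|x|}$. The functionals $O^j_t(\varphi)$ are local. In $L^2$ in the bulk,*
$$O^j_t(\varphi)=M_t(f)+o(1),\qquad\partial_hO_t^j(\varphi)=M_t(\partial_hf)+o(1),$$
*where $\hat f=\hat\varphi\,\mathbf e^*$ for $j=1$ and $\hat f=\hat\varphi\,\mathbf a^*$ for $j=2$.*

*Proof.* For the weights defining $\hat s_t$, the mass of $\mu$ tends to a positive constant. Lemmas 5 and 7 give
$$R:=(\hat s_t^2+N^{-1})/\sigma(x)^4=1+\mathcal O(\sqrt\varepsilon).$$
Hence $\mathbb P(R<\frac12)\le C_ke^{C_k|x|}N^{-k}$ for every $k$. Also $R\ge N^{-1}\sigma(x)^{-4}$. So each positive or negative moment of $R$ is at most $Ce^{C|x|}$, and $\log R=\mathcal O(\sqrt\varepsilon)$. The inverse function of $\log\sigma$ has bounded derivatives, which proves the claims on $\hat X_t$.

The bound on $E_\pm$ gives $O^1_t(\varphi)=\int\varphi(s-t)\,dB_s+\text{small}$.

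For $O^2$, first replace $\hat X_t$ by a free level $x'$ and apply Lemma 7. The measure $\mu$ is a sum of translates of one measure, with coefficients $\varphi_i$. By Poisson summation and the two vanishing moments of $\varphi$, its mass and first moment are $O(N^{-k})$ for every $k$. Taylor's formula and Lemma 5(i) give
$$\frac1\varepsilon\int\sigma(x+X_s-X_t)^2\mu(ds)=2\sigma\sigma'(x)\int(G_s-G_t)\,\mu(ds)+\text{small}.$$
By Lemma 5(iii), the statistic is local jointly in $(x,x')$. By property 4, taking $x'=x$ instead of $x'=\hat X_t$ therefore has a small effect.

At $x'=x$, the first term in Lemma 7 is $\Xi_t(\varphi)$. By (5), the measure $2\sigma\sigma'(x)\mu$ gives mass $(\iota+o(1))\Delta\varphi_i$ to cell $i$. Thus
$$O^2_t(\varphi)=\iota^{-1/2}\,\Xi_t(\varphi)+\iota^{1/2}\int\varphi(s-t)G_s\,ds+o(1),$$
which is the claim. Neither $\Xi_t$ nor $\mu$ depends on $\vartheta$, and small terms have small derivatives. So the same argument applies to $\partial_h$. ∎

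An *observable form* is a finite sum of statistics $a(\hat X_t)\,O_t^j(\varphi)\,O_t^{j'}(\varphi')$, with $a\in C_c^\infty$ and $\varphi,\varphi'\in\mathcal D_0$. By Lemma 8, it is local and has a symbol.

**Lemma 9 (bias removal).** *For each observable form $\Phi$ there is a deterministic local function $b_t(x,\vartheta)=\mathbb E\Phi_t+\mathcal O(\sqrt\varepsilon)$, linear in $\Phi$ and independent of $x_0$, with the following property. The statistic*
$$\Psi(\vartheta)=\int_0^N\big(\Phi_t-b_t(\hat X_t,\vartheta)\big)\,dt$$
*satisfies $N^{-1/2}\Psi(\vartheta)=\mathbb I(v^\Phi)+o(1)$ in $L^2$ when $\vartheta$ is the true value.*

*Proof.* Put $\Phi^{(0)}=\Phi$, $b^{(k)}=\mathbb E\Phi^{(k)}$, $v^{(k)}=v^{\Phi^{(k)}}$ and
$$\Phi_t^{(k+1)}(x)=\langle\partial_xv_t^{(k)}(x),DX_t\rangle+b_t^{(k)}(x)-b_t^{(k)}(\hat X_t).$$
By Lemmas 5(ii) and 8 and induction, $\Phi^{(k)}=\mathcal O(\varepsilon^{k/2})$. By (8),
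$$\Phi_t^{(k)}(X_t)-b_t^{(k)}(\hat X_t)=\delta\big(v_t^{(k)}(X_t)\big)+\Phi_t^{(k+1)}(X_t).$$
Sum over $0\le k<k_0=\lceil2/H_n\rceil$, and set $b=\sum_{k<k_0}b^{(k)}$. By (7), $\mathbb I(v^{(k)})\to0$ for $k\ge1$. The final remainder contributes $O(\sqrt N\varepsilon^{k_0/2})=O(N^{-1/2})$. ∎

## 5. The score

Fix $h\in\mathbb R^3$, and write a dot for $\partial_h$.

### The symbol of the score

Take $\chi\in\mathcal D$ with $\int\chi=1$. For $j=1,2$, let $Q_j=\dot\kappa_j-\chi*\dot\kappa_j$. This lies in $L^2(\mathbb R_+)$, because its tail is $O(r^{H-3/2}\log r)$.

The ratio of the Laplace transforms of $\dot\kappa_j$ and $\kappa_2$ is affine in $\log z$. Its product with the Laplace transform of $\chi$ lies in the Hardy space $H^2$. Hence $\chi*\dot\kappa_j=\kappa_2*P_j$ for some $P_j\in L^2(\mathbb R_+)$, and
$$\dot\kappa_j=\kappa_2*P_j+Q_j.\tag{10}$$
Both $P=(P_1,P_2)$ and $Q=(Q_1,Q_2)$ are $L^2$-continuous in $\vartheta$. At $\theta_*$, define
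$$\mathsf A=\begin{pmatrix}0&0&0\\ \hat P_1&\hat P_2&0\\ \sqrt\iota\,\hat Q_1&\sqrt\iota\,\hat Q_2&0\end{pmatrix},\qquad\text{so that}\quad\mathbf e\mathsf A=0,\quad\mathbf a\mathsf A=\dot{\mathbf a}.\tag{11}$$
Let $\Pi(x,\lambda)$ be the orthogonal projection onto the span of $\mathbf e^*$ and $\mathbf a^*$. Set
$$\mathsf S_h=\Pi(\operatorname{sym}\mathsf A)\Pi.$$
With $C=1+|a_2|^2$, the vectors $\mathbf e^*$ and $C^{-1/2}(0,\bar a_2,1)^\top$ are an orthonormal basis of this span. By (11), in this basis $\mathsf S_h$ has diagonal entries $0$ and $\operatorname{Re}(\dot a_2\bar a_2)/C$. Its off-diagonal entries have modulus $|\dot a_1|/(2\sqrt C)$. Hence
$$(\mathsf S_h,\mathsf S_h)_x=h^\top I_{\theta_*}(x)h.\tag{12}$$

Let $\mathbb S$ be the real Hilbert space of Hermitian matrix functions with $\mathsf S(x,-\lambda)=\overline{\mathsf S(x,\lambda)}$, normed by
$$\|\mathsf S\|_{\mathbb S}^2=\int(\mathsf S,\mathsf S)_x\,e^{-|x|^{3/2}}dx.$$
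The expected occupation density of $X^*$ is bounded, since $\int_0^1u^{-H_*}du<\infty$, and it has Gaussian tails. Therefore
$$\mathbb E\int_0^1(\mathsf S,\mathsf S)_{X_u^*}\,du\le C_*^2\|\mathsf S\|_{\mathbb S}^2,\tag{13}$$
with $C_*$ locally bounded in $(\theta_*,x_*)$.

A *null symbol* is a finite sum of terms $a(x)\operatorname{sym}(\hat f\hat g^*)$, where $a\in C_c^\infty$, $f\in\mathcal D^3$ and
$$\hat g=(\hat\psi/\hat\kappa_2)\,(0,1,-a_2)^\top,\qquad\psi\in\mathcal D.\tag{14}$$

**Lemma 10.** *Symbols of observable forms are dense in $\mathbb S_0=\{\mathsf S:\mathsf S=\Pi\mathsf S\Pi\}$. The span of one countable family of forms suffices for all $\theta_*$. Null symbols are dense in $\mathbb S_0^\perp$.*

*Proof.* Let $a$ range over a countable dense subset of $C_c^\infty$. Let $\varphi,\varphi'$ range over the positive rational translates of one nonzero $\varphi_0\in\mathcal D_0$.

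Suppose $\mathsf S\in\mathbb S_0$ is orthogonal to the resulting symbols. Then for almost every $x$ and all $\mathbf b,\mathbf b'\in\{\mathbf e,\mathbf a\}$, the integrable function $|\hat\varphi_0|^2\,\mathbf b\,\mathsf S\,\mathbf b'^*$ has Fourier transform zero on $\mathbb Q$. It therefore vanishes almost everywhere. The zeros of $\hat\varphi_0$ are isolated, so $\mathsf S=0$.

The vector $(0,1,-a_2)^\top$ spans $\ker\Pi$, so null symbols lie in $\mathbb S_0^\perp$. If $\mathsf S$ is orthogonal to all of them, the same translation argument gives $\mathsf S(\mathrm{Id}-\Pi)=0$. Since $\mathsf S$ is Hermitian, $\mathsf S\in\mathbb S_0$. ∎

### Three kinds of vector field

None of the following fields moves the variables $z_{i,0}$.

**Correcting fields.** Given random variables $r_\alpha$, put
$$u^r=\frac{(\bar\rho,-\rho,0)}{\bar\rho\,\sigma(X)}\sum_\alpha\frac{r_\alpha e_\alpha}{1+\tau_l^2}+(0,0,1)\sum_\alpha\frac{\tau_lr_\alpha e'_\alpha}{1+\tau_l^2}.$$
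The direction $(\bar\rho,-\rho,0)$ is pointwise orthogonal to every $DX_s$. So (4) gives the identity below. The bound follows from orthonormality, Meyer's inequality and the moments of $\sup_s\sigma(X_s)^{-1}$:
$$D_{u^r}y_\alpha=r_\alpha,\qquad\|\delta(u^r)\|_2^2\lesssim\sum_\alpha\frac{\|r_\alpha\|_{1,4}^2}{1+\tau_l^2}.\tag{15}$$

**Dilation fields.** For $l\ge1$, with $c=c_l$ and $\bar c=\bar c_l$, put
$$d_\alpha(x)=\frac{\sigma'}\sigma\Big((c^4\beta_\alpha-c\bar c^3z_\alpha)\,e_\alpha,\ \ 0,\ \ \big(c\bar c(1+c^2)\beta_\alpha+c^2\bar c^2z_\alpha\big)\,e'_\alpha\Big).$$
Using $c^2+\bar c^2=1$, one checks that
$$D_{d_\alpha}\big(\sigma(x)\beta_\alpha+\tau_lz_\alpha\big)=\sigma'(x)\beta_\alpha,\qquad\delta(d_\alpha)=p_l(V_\alpha^2-1).\tag{16}$$
For $\psi\in\mathcal D$, let $d_t[\psi]=\varepsilon\sum_{i,\,l\ge1}\psi(t_i-t)\,d_\alpha$. The coefficients of $d_\alpha$ and their $x$-derivatives are $O(c_l)$. By (5), $d_t[\psi]$ is a local field. Its divergence is $\Xi_t(\psi)$.

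**Lemma 11.** *Let $F$ be local and $u=\int F_t(X_t)\,d_t[\psi](X_t)\,dt$. Uniformly in $\alpha$, in every norm $\|\cdot\|_{1,p}$,*
$$D_uy_\alpha=\varepsilon\,\mathbf 1_{l\ge1}\,\sigma'(X_{t_i})\beta_\alpha\int F_t(X_t)\psi(t_i-t)\,dt+o(\varepsilon).$$

*Proof.* Sizes refer to the norms $\|\cdot\|_{1,p}$. On each cell, the first components of $d_t[\psi](X_t)$ and of $u$ have integral zero. By (5), they have $L^2$ size $O(\sqrt\Delta)$ there.

The third component of $Dy_\alpha$ is $\tau_le'_\alpha$. The first is $\sigma(X)e_\alpha+\varepsilon W_\alpha$, where
$$W_\alpha(r)=\int\sigma'(X_s)\,\kappa_1(s-r)\,e_\alpha(s)\,dB_s.$$
In pairing $\sigma(X)e_\alpha$ with $d_t[\psi](X_t)$, only $|t-t_i|\le L$ matters. Replacing $\sigma(X)$ by $\sigma(X_t)$ therefore costs $O(\varepsilon\sqrt\Delta)$. Then (16) gives the stated main term, up to $O(\varepsilon^2)$.

It remains to bound the pairing with $\varepsilon W_\alpha$. On the cell $j$ places before cell $i$, we may subtract from $\kappa_1(s-\cdot)$ its mean over that cell. What remains has $L^2$ norm $O(\Delta^H(1+j)^{H-3/2})$, uniformly for $s$ in cell $i$. By the Hilbert-valued BDG inequality, the same bound holds for $W_\alpha$ minus its mean on that cell. Cauchy–Schwarz on each cell bounds the total by a constant times
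$$\varepsilon\Delta^{H+1/2}\sum_{j\le N/\Delta}(1+j)^{H-3/2}\lesssim\varepsilon\big(\Delta^{H+1/2}+\Delta N^{H-1/2}\big)\log N.$$
This is $o(\varepsilon)$, because $\Delta\asymp N^{-H/2}$ and $H_*<1$. ∎

**Null fields.** For $\psi\in\mathcal D$, let $\psi^\sharp$ solve $\kappa_2*\psi^\sharp=\psi$. It is a multiple of the fractional derivative of $\psi$ of order $H+\frac12$. So it is smooth, supported in $(1,\infty)$, and $O(r^{-H-3/2})$. Thus
$$n_t[\psi]=(0,\psi^\sharp(\cdot-t),0)-d_t[\psi]$$
is a local field. Its divergence is $M_t(g)+o(1)$, with $g$ as in (14).

The derivative of $y_\alpha$ along the first summand is
$$\varepsilon\int\sigma'(X_s)\psi(s-t)e_\alpha(s)\,dB_s=\varepsilon\sigma'(X_{t_i})\psi(t_i-t)\beta_\alpha+o(\varepsilon).$$
It vanishes unless $|t-t_i|\le L$. By Lemma 11, for local $F$ the field $u=\int F_t(X_t)\,n_t[\psi](X_t)\,dt$ satisfies
$$\|D_uy_\alpha\|_{1,4}=o(\varepsilon)\quad(l\ge1),\qquad\|D_uy_\alpha\|_{1,4}=O(\varepsilon)\quad(l=0).\tag{17}$$

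We also need the symbols of these fields. Let $f\in\mathcal D^3$, and let $w$ be a deterministic shift of $B'$ or a field $d_t[\psi]$. Then
$$\delta\big(M_t(f)w\big)=M_t(f)\,\delta(w)-D_wM_t(f),\qquad\operatorname{Var}D_wM_t(f)=O(\varepsilon^2).\tag{18}$$
For a shift of $B'$, the derivative is constant. For $d_t[\psi]$, the part coming from $f_1$ has variance $O(\varepsilon^2\|f_1\|_2^2)$ by Bessel's inequality. The part coming from $f_3$ is a sum of independent terms, with total variance $O(\varepsilon^4\Delta^{-1}\sum_lc_l^2)=O(\varepsilon^2)$.

Consequently, every null symbol is the symbol of a finite sum of fields $a(x)M_t(f)\,n_t[\psi]$.

### Approximating the score

**Proposition 12.** *There is a normalized score $\Lambda_n(\vartheta)$, a function of $Y$, such that*
$$\partial_h\mathbb E_\vartheta\, g(Y)=\sqrt N\,\mathbb E_\vartheta\big[g(Y)\,h^\top\Lambda_n(\vartheta)\big],\qquad g\in C_b^1.\tag{19}$$
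*Let $\Phi$ be an observable form with symbol $\mathsf S$, and let $\Psi$ be as in Lemma 9. Along admissible sequences of true values $\vartheta$:*

*(a) $\limsup\mathbb E\,|h^\top\Lambda_n(\vartheta)-N^{-1/2}\Psi(\vartheta)|\le C_*\|\mathsf S-\mathsf S_h\|_{\mathbb S}$.*

*(b) With the data held fixed, $-N^{-1}\partial_h\Psi(\vartheta)\to\int_0^1(\mathsf S,\mathsf S_h)_{X_u^*}\,du$ in $L^1$. Also $\mathbb E\sup_{\Theta_n}|\nabla^2\Psi|=O(N)$.*

*Proof.* (a) We construct a field $u$ with $D_uY=\dot Y$.

*Step 1: remove the low frequencies.* Let $u^0$ have only a second component, equal to
$$\int_0^sP_1(s-r)\,dB_r+\int_0^sP_2(s-r)\,dB'_r.$$
This process is adapted. The stochastic Fubini theorem and (10) give
$$\dot y_\alpha-D_{u^0}y_\alpha=\varepsilon\int\sigma'(X_s)\,\Gamma_s\,e_\alpha(s)\,dB_s=\varepsilon\sigma'(X_{t_i})\Gamma_{t_i}\beta_\alpha+o(\varepsilon),\tag{20}$$
where $\Gamma_s=\int_0^sQ_1(s-r)\,dB_r+\int_0^sQ_2(s-r)\,dB'_r$. The error is uniform in $\|\cdot\|_{1,4}$, by the $L^2$-continuity of translations of $Q$.

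*Step 2: approximate by local fields.* Fix $\varepsilon_0>0$, and write $\check f(r)=f(-r)$. Choose $\psi\in\mathcal D$ and $f,g\in\mathcal D^2$ such that, at $\theta_*$,
$$\|\psi*\check f-P\|_2+\|\psi*\check g-Q\|_2\le\varepsilon_0.$$
A narrow mollifier translated far to the right serves as $\psi$. Give $f$ and $g$ a zero third component, and set
$$v^1_t=M_t(f)\,(0,\psi(\cdot-t),0),\qquad v_t^2=M_t(g)\,d_t[\psi].$$
On $[L,N-L]$, the field $u^0-\int v^1_t\,dt$ is a Wiener integral with kernel $P-\psi*\check f$. Hence
$$\limsup\|N^{-1/2}\delta(u^0)-\mathbb I(v^1)\|_2\le C\varepsilon_0.$$
Here and below, $C$ does not depend on $\varepsilon_0$.

By (18), the symbol of $v^1+v^2$ is within $C\varepsilon_0$ of $\operatorname{sym}\mathsf A$ in $\mathbb S$. Since $\mathsf S_h-\operatorname{sym}\mathsf A\in\mathbb S_0^\perp$, Lemma 10 gives a finite sum $v^3$ of fields of the form $a(x)M_t(\cdot)n_t[\cdot]$ such that $v=v^1+v^2+v^3$ has symbol within $C\varepsilon_0$ of $\mathsf S_h$.

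*Step 3: correct exactly.* Put
$$u^1=u^0+\int(v^2_t+v^3_t)(X_t)\,dt,\qquad r_\alpha=\dot y_\alpha-D_{u^1}y_\alpha.$$
By (20), Lemma 11 and (17), $\|r_\alpha\|_{1,4}\le(C\varepsilon_0+o(1))\varepsilon$ if $l\ge1$ and $t_i\in[L,N-L]$. For all other $\alpha$, this norm is $O(\varepsilon)$. By (15) and (5),
$$\|\delta(u^r)\|_2^2\le(C\varepsilon_0^2+o(1))N+O(N\varepsilon^2/\Delta)+O(1).$$
The field $u=u^1+u^r$ satisfies $D_uy_\alpha=\dot y_\alpha$ and $D_uz_{i,0}=0$. Hence $D_uY=\dot Y$. Duality gives (19), with
$$h^\top\Lambda_n=N^{-1/2}\,\mathbb E[\delta(u)\mid Y].$$
Identity (19) determines this variable, so it is linear in $h$ and independent of our choices.

*Step 4: compare with the statistic.* By Steps 2 and 3 and Lemma 9,
$$\limsup\big\|N^{-1/2}\big(\delta(u)-\Psi(\vartheta)\big)-\mathbb I(v-v^\Phi)\big\|_2\le C\varepsilon_0.$$
Proposition 6, the $L^2$ bound (7) and (13) give
$$\limsup\mathbb E\,|\mathbb I(v-v^\Phi)|\le C_*\|\mathsf S-\mathsf S_h\|_{\mathbb S}+C\varepsilon_0.$$
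Since $\Psi(\vartheta)$ is a function of $Y$, we may condition on $Y$. Letting $\varepsilon_0\to0$ proves (a).

(b) We have $\partial_h\Psi=-\int\partial_hb_t(\hat X_t,\vartheta)\,dt$. The bound on $\nabla^2\Psi$ follows from the locality of $b$ and the exponential moments of $\hat X_t$.

For the limit, we may assume $\mathsf S=a\operatorname{sym}(\hat f\hat g^*)$, with $f,g$ as in Lemma 8. By Lemmas 8 and 9,
$$\partial_hb_t\to a\,\big(\langle\dot f,g\rangle+\langle f,\dot g\rangle\big)\quad\text{in the bulk}.$$
By (11), $\dot f$ and $\dot g$ have Fourier transforms $\mathsf A^*\hat f$ and $\mathsf A^*\hat g$. By Parseval's identity, the limit equals $(\mathsf S,\operatorname{sym}\mathsf A)_x=(\mathsf S,\mathsf S_h)_x$. Apply (9). ∎

By Lemma 10, $\|\mathsf S-\mathsf S_h\|_{\mathbb S}$ can be made arbitrarily small. Part (a), Lemma 9, Proposition 6 and (12) therefore give
$$\Lambda_n(\vartheta)\to J^{1/2}\zeta\quad\text{stably, along every admissible sequence},\tag{21}$$
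where $J$ is computed from $\theta_*$ and $X^*$.

## 6. Proofs of the main results

### The information matrix

Put $w_u(\lambda)=(1+(\lambda/\lambda_u)^p)^{-1}$, $s_1=\rho h_2+h_3$ and $s_2=h_2-\rho h_3/\bar\rho^2$. The map $(h_2,h_3)\mapsto(s_1,s_2)$ is invertible. Formula (2) becomes
$$h^\top Jh=\frac1\pi\int_0^1\!\!\int_0^\infty\Big\{\frac{w_u}{\bar\rho^2}\Big[(s_1-\rho h_1\log\lambda)^2+\frac{\pi^2\rho^2h_1^2}4\Big]+2w_u^2\,(s_2-h_1\log\lambda)^2\Big\}d\lambda\,du.$$
This is positive for $h\ne0$.

The number $J_H$ is its minimum over $s_1,s_2$ at $h_1=1$. The beta integrals
$$\int_0^\infty\frac{v^z\,dv}{1+v^p}=\frac{\pi/p}{\sin(\pi(z+1)/p)},\qquad\int_0^\infty\frac{v^z\,dv}{(1+v^p)^2}=\Big(1-\frac{z+1}p\Big)\frac{\pi/p}{\sin(\pi(z+1)/p)}$$
show that the two weights have masses $A$ and $2HA/p$. Their second logarithmic derivatives at $z=0$ show that $\log v$ has variances $A^2$ and $A^2-1/(4H^2)$ under the normalized weights. Substituting $\lambda=\lambda_uv$ adds $\mathcal V$ to both variances. This proves (3).

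### Proof of Theorem 1

Take $\theta_*=\theta$ and $H_n=H$. The parameter $\theta+sR_nh$ has coordinate $\vartheta_s=\theta+sh/\sqrt N$. Write $\mathbb E_s$ for the corresponding expectation, for $0\le s\le1$. Given $\rho B+\bar\rho B'$, the vector $Y$ is a nondegenerate Gaussian. So all these laws are equivalent.

Fix $\varepsilon_0\in(0,1]$ and an observable form with $\|\mathsf S-\mathsf S_h\|_{\mathbb S}\le\varepsilon_0$. Put $T=N^{-1/2}\Psi(\theta)$ and $\hat J=-N^{-1}\partial_h\Psi(\theta)$. Every sequence $\vartheta_{s_n}$ is admissible. Proposition 12 and Taylor's formula therefore give
$$\limsup_n\sup_{s\in[0,1]}\mathbb E_s\big|h^\top\Lambda_n(\vartheta_s)-T+s\hat J\big|\le C_*\varepsilon_0.\tag{22}$$

The integrated form of (19) is an identity between finite signed measures, so it holds for all bounded measurable functions. Let $E=\{|T|\le c,\ |\hat J|\le c\}$. For measurable $|g|\le1$, put $g_s=g\,\mathbf 1_E\,e^{-sT+s^2\hat J/2}$. The product rule gives
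$$\mathbb E_1g_1-\mathbb E_0g_0=\int_0^1\mathbb E_s\big[g_s\,\big(h^\top\Lambda_n(\vartheta_s)-T+s\hat J\big)\big]\,ds.$$
Take the supremum over $g$ and use (22):
$$\limsup_n\mathbb E_0\Big[\mathbf 1_E\Big|\frac{d\mathbf P^n_{\theta+R_nh}}{d\mathbf P^n_\theta}\,e^{-T+\hat J/2}-1\Big|\Big]\le e^{2c}C_*\varepsilon_0.$$

Set $\Lambda_n=\Lambda_n(\theta)$. By Proposition 12, (12) and (13),
$$\limsup_n\mathbb E_0\big(|T-h^\top\Lambda_n|+|\hat J-h^\top Jh|\big)\le C\varepsilon_0.$$
By Proposition 6 and (13), $\limsup_n\mathbf P^n_\theta(E^c)\le C/c$, with $C$ independent of $\varepsilon_0$. Let $n\to\infty$, then $\varepsilon_0\to0$, then $c\to\infty$. This proves the expansion with $J$ in place of $J_n$.

By Lemma 8, $J_n=N^{-1}\int_0^{N-3}I_\theta(\hat X_t)\,dt$ converges to $J$. The stable limit is (21). ∎

### Proof of Theorem 2

**A pilot estimator.** We first construct $\tilde\theta$ with error $o_P((\log n)^{-4})$, locally uniformly in $(\theta,x_0)$. In this step we use the original time scale, and $c>0$ denotes locally uniform constants.

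Averages of $\lceil\sqrt n\rceil$ neighboring observations estimate $S_u$ with error $O(n^{-1/4})$ in every $L^p$. Take their realized variance at spacing $n^{-1/4}$ over a window of length $n^{-1/8}$, and divide by that length. This estimates $\sigma(X_u)^2$ with $L^2$ error $O(n^{-c})$. Hence $S$ and $X$ can be estimated with maximal error $O_P(n^{-c})$ on the grid of mesh $\ell=1/(2\lceil e^{\sqrt{\log n}}\rceil)$. This error is smaller than every power of $\ell$.

With $\nabla_j$ the increment over $[j\ell,(j+1)\ell]$,
$$\ell\sum_j(\nabla_jX)^2=\eta^2\ell^{2H}\Big(\frac1{\Gamma(2H+1)\sin\pi H}+O_P(\ell^c)\Big),$$
$$\ell\sum_j\frac{\nabla_jX\,\nabla_jS}{\sigma(X_{j\ell})}=\eta\,\ell^{H+1/2}\Big(\frac\rho{\Gamma(H+\frac32)}+O_P(\ell^c)\Big).$$
Indeed, $\nabla_jS/\sigma(X_{j\ell})=\nabla_jB+O(\ell^{H+1/2})$ in $L^2$. Also, $\ell^{-H}\nabla_jX$ differs from stationary fractional Gaussian noise by $O((1+j)^{H-1})$ in $L^2$. All correlations decay polynomially, so Wick's formula bounds the variances.

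Solve the first relation at meshes $\ell$ and $2\ell$ for $(H,\eta)$, and the second for $\rho$. The error is $O_P(\ell^c\log(1/\ell))$, which suffices.

**Estimating equations.** Let $H_n$ be $\tilde H$ rounded to the grid $(\log n)^{-2}\mathbb Z$. With probability tending to one, it is one of the two deterministic grid points next to the true $H$. Sections 2–5 apply to each of them. Since $\log N$ changes only by $O(1/\log n)$, either choice changes $R_n^{-1}$ and $\Lambda_n$ by a left factor $\mathrm{Id}+o(1)$.

In the coordinate $\vartheta$, let $\mathcal B$ be the closed ball of radius $(\log n)^{-2}$ around the pilot. With probability tending to one, $\mathcal B\subset\Theta_n$ and the true value lies in the concentric ball of half the radius.

Enumerate the countable family of forms in Lemma 10, with symbols $\mathsf S^j$ and statistics $\Psi^j$. Let $\mathsf S_{(i)}$ be $\mathsf S_h$ for the $i$th coordinate vector $h$. Define
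$$\omega_k(\theta)^2=\min_{W\in\mathbb R^{3\times k}}\Big\{\sum_{i=1}^3\Big\|\mathsf S_{(i)}-\sum_{j\le k}W_{ij}\mathsf S^j\Big\|_{\mathbb S}^2+\frac{|W|^2}k\Big\},$$
with all symbols evaluated at $\theta$. The symbols are continuous in $\theta$, hence so are $\omega_k$ and the unique minimizer $W^k(\theta)$. By Lemma 10, $\omega_k\downarrow0$. By Dini's theorem, the convergence is locally uniform. Put
$$F_k(\vartheta)=W^k(\tilde\theta)\,\big(\Psi^1(\vartheta),\dots,\Psi^k(\vartheta)\big)^\top.$$

With $\vartheta$ the true value, let
$$\mathcal E_{n,k}(\theta,x_0)=\mathbb E\Big[1\wedge\Big(|N^{-1/2}F_k(\vartheta)-\Lambda_n|+\sup_{\mathcal B}|N^{-1}\nabla F_k+J|\Big)\Big].$$
Proposition 12 applies along every convergent sequence of true values. With (13), it gives for every compact parameter set $\mathcal K$
$$\limsup_n\sup_{\mathcal K}\mathcal E_{n,k}\le C_{\mathcal K}\sup_{\mathcal K}\omega_k.$$
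A diagonal argument over an exhaustion by compact sets yields one deterministic sequence $k_n$ with $\mathcal E_{n,k_n}\to0$ locally uniformly.

Since $J$ is invertible, with probability tending to one the map $\vartheta'\mapsto\vartheta'+(NJ)^{-1}F_{k_n}(\vartheta')$ is a contraction of $\mathcal B$ into itself. So $F_{k_n}$ has a unique zero $\hat\vartheta$ in $\mathcal B$, and
$$\sqrt N(\hat\vartheta-\vartheta)=J^{-1}\Lambda_n+o_P(1).$$
Let $\hat\theta_n$ be the corresponding value of $\theta$, or a fixed point of the parameter set if the construction fails. No step uses $x_0$. The theorem now follows from (21). ∎

### Proof of Corollary 3

Formula (3) was proved above. The local asymptotic minimax theorem for LAMN families [11] bounds the local maximal risk, for bowl-shaped losses, from below by the risk of $J^{-1/2}\zeta$. Applied to the first coordinate, it gives the stated inequality.

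Theorem 2 holds along $\theta+R_nh_n$ for every bounded sequence $h_n$. This gives equality for $\hat\theta_n$. ∎

### Proof of Proposition 4

Convergence in probability and stable convergence persist under densities that converge in $L^1$. This gives Theorem 2 and the limits of $\Lambda_n$ and $J_n$.

For the likelihood expansion, let $\theta_n=\theta+R_nh$. Let $Y^\theta$ be the data generated with parameter $\theta$, and put $\phi_\theta(y)=\mathbb E[Z_\theta\mid Y^\theta=y]$. The new likelihood ratio is the old one times $\phi_{\theta_n}/\phi_\theta$.

The path $S^\theta$ determines $X$ through its quadratic variation. It then determines $B$, and $B'$ by inverting the fractional integral. So $Z_\theta$ is an $L^1$ limit of bounded continuous functions of finitely many values of $S^\theta$.

Local averages of either $Y^\theta$ or $Y^{\theta_n}$ converge to those values. A diagonal argument gives functions $\hat Z_n$ such that $\hat Z_n(Y^\theta)$ and $\hat Z_n(Y^{\theta_n})$ both converge to $Z_\theta$ in $L^1$. Hence $\phi_\theta-\hat Z_n\to0$ under $\mathbf P^n_\theta$, and $\phi_{\theta_n}-\hat Z_n\to0$ under $\mathbf P^n_{\theta_n}$.

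Theorem 1 implies contiguity, so the second limit also holds under $\mathbf P_\theta^n$. Since $Z_\theta>0$ almost surely under the new law, $\phi_{\theta_n}/\phi_\theta\to1$ in probability under that law. ∎
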